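\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{result}{Main result}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{assum}{Assumption}
\newtheorem{exam}[theo]{Example}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Strong well-posedness of stochastic Volterra equations with non-degenerate noise: a sharp Nakao--Le Gall theorem}
\author{Claude}
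\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much Sobolev regularity a non-degenerate diffusion coefficient needs in order that a scalar stochastic Volterra equation have a strong solution. The kernel is completely monotone and comparable to $t^{H-1/2}$ with $H\in(0,\frac12]$, and the drift is bounded and measurable. We prove strong existence and pathwise uniqueness for diffusion coefficients of regularity $W^{s,2}$ with $s>1-H$. For $H<\frac12$ this exponent is optimal. In fact, for a non-decreasing coefficient with a single cusp of order $\gamma$, the equation is strongly well-posed if $\gamma>\frac12-H$ and has no strong solution if $\gamma<\frac12-H$. Thus non-degenerate noise restores pathwise uniqueness well below the Mytnik--Salisbury threshold, while Nakao's theorem fails for every $H<\frac12$.
\end{abstract}

\noindent\textbf{Keywords:} Stochastic Volterra equation; pathwise uniqueness; strong solution; regularization by noise; local time.

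\section{Introduction}

This paper concerns the scalar stochastic Volterra equation (SVE for short)
\begin{equation}\label{SVE}
X_t=x(t)+\int_0^tK(t-r)b(X_r)\dd r+\int_0^tK(t-r)\sigma(X_r)\dd W_r,\qquad t\in[0,T],
\end{equation}
driven by a one-dimensional Brownian motion $W$. The model case is the fractional kernel $K(t)=t^{\alpha-1}/\Gamma(\alpha)$ with $\alpha\in(\frac12,1]$, and we write $H=\alpha-\frac12$. For $\alpha=1$ and constant $x$, \eqref{SVE} is a stochastic differential equation (SDE). For $\alpha<1$ the solution is rougher than Brownian motion and is not a semimartingale. Equations of this kind underlie the rough volatility models.

For scalar SDEs, non-degenerate noise gives uniqueness in law, and it also gives strong solutions. If $\sigma$ may vanish, the H\"older exponent $\frac12$ of Yamada and Watanabe \cite{YW71} cannot be lowered. If $\sigma$ is bounded away from zero, the drift may be merely measurable \cite{Zv74}, and it is enough that $\sigma$ have bounded variation (Nakao \cite{Na72}) or finite quadratic variation (Le Gall \cite{LG83}). In the Sobolev scale this corresponds to half a derivative in $L^2$; see \cite{CJ18}. Barlow's examples \cite{Ba82} show that continuity alone is not enough.

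For SVEs, Hamaguchi \cite{Ha23} proved that non-degenerate noise gives uniqueness in law when $\sigma$ is $\gamma$-H\"older and the \emph{balance condition} $\alpha\gamma>\frac12$ holds. He recorded pathwise uniqueness without this condition as an open problem. We ask whether non-degenerate noise regularizes \eqref{SVE} in the strong sense, and how far below the balance condition it does so. Theorems \ref{thmA} and \ref{thmB} give the following answer.

\begin{result}[Rough statement]
Let $K$ be completely monotone and comparable to $t^{\alpha-1}$, let $b$ be bounded and measurable, and let $\sigma$ be bounded and bounded away from zero. If $\sigma$ has $s>1-H$ derivatives in $L^2$, then \eqref{SVE} has a pathwise unique strong solution. If $H<\frac12$, then for every $s<1-H$ there is such a $\sigma$ with $s$ derivatives in $L^2$ for which no strong solution exists.
\end{result}

Both sides of the threshold are visible on the single family
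\begin{equation}\label{cusp}
\sigma_\gamma(y):=1+(y^+\wedge1)^\gamma,\qquad\gamma\in(0,1].
\end{equation}
The equation is strongly well-posed if $\alpha+\gamma>1$ and has no strong solution if $\alpha+\gamma<1$. For $H=0.1$, for instance, the critical exponent is $\gamma=0.4$, whereas the balance condition requires $\gamma>\frac56$. Since $\sigma_\gamma$ is monotone, Nakao's theorem fails as soon as $\alpha<1$.

The closest earlier results are the following.
\begin{itemize}
\item \underline{Pathwise uniqueness under the balance condition.} Mytnik and Salisbury \cite{MS15} proved it for the fractional kernel, and Pr\"omel and Scheffels \cite{PS22} added Lipschitz drifts. The corresponding exponent for the stochastic heat equation is $\frac34$; see Mytnik and Perkins \cite{MP11}, and Li, Xiong and Yang \cite{LXY26} for the endpoint. These results make no use of non-degeneracy.
\item \underline{Non-uniqueness for degenerate coefficients.} Neuman \cite{Ne26} and Huber \cite{Hu26a} showed that pathwise uniqueness fails in the rough Heston model. Xiong and Zheng \cite{XZ26} and Huber \cite{Hu26b} treated $\sigma(y)=(y^+)^\gamma$ with $\alpha\gamma<\frac12$. So the balance condition is sharp when $\sigma$ may vanish. For the heat equation see \cite{BMP10,MMP14}.
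\item \underline{Uniqueness in law for non-degenerate coefficients.} Besides \cite{Ha23}, Han \cite{Han26} obtained it for the heat equation with any positive H\"older exponent. These results do not say whether the solution is strong.
\end{itemize}
We know of no earlier theorem giving pathwise uniqueness for a singular kernel and a class of diffusion coefficients that violate the balance condition. Our counterexample also differs from those above: the coefficient never vanishes, and the critical exponent is a different one.

We now outline the proofs. Let $Z$ be the difference of two solutions. Non-degeneracy gives bounded conditional densities, so a solution spends little time near the points where $\sigma$ is rough. On a time interval $J$, the martingale driving $Z$ therefore has quadratic variation at most about $|J|^{1-H}\sup_J|Z|^{2s}$. This bound improves itself, and makes $Z$ H\"older of order almost $H/(2(1-s))$ at its zeros. That order exceeds $\frac12$ exactly when $s>1-H$, and then the It\^o correction in a Yamada--Watanabe argument vanishes. The idea that $Z$ is smoother near its zeros comes from \cite{MP11,MS15}. The passage to measurable drifts by comparison and Girsanov's theorem follows the strategy of Gy\"ongy and Pardoux \cite{GP93}.

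For the counterexample we suppose that a strong solution exists and evaluate it on two highly correlated Brownian motions. This way of testing measurability goes back to Tsirelson \cite{Ts97}. We then show that the small discrepancy between the noises is amplified from each time scale to the next. The cusp acts only on the zero set of the solution, which is a random fractal. We condition on a coarse version of that set, and use the potential of its local time to build martingales that must return to zero. Counting their excursions gives the sharp exponent. The counting is related in spirit to the cluster arguments of \cite{BMP10,MMP14}.

Section \ref{sol} fixes the solution concepts, Section \ref{main} states the results, and Section \ref{proof} proves them. A density estimate is proved in the Appendix.

\subsection*{Notations}
The horizon $T\in(0,\infty)$ is arbitrary and fixed. Filtrations satisfy the usual conditions, $\bE_u$ is conditional expectation given $\cF_u$, and $\|\cdot\|_q$ is the norm of $L^q(\Omega)$. The letter $J$ denotes an interval of length $|J|$, and $*$ is convolution on $[0,\infty)$. Constants $c,C,C_q\in(0,\infty)$ may change from line to line, and $u\asymp v$ means $cv\le u\le Cv$. The letter $\Xi$ denotes a random constant, at least $1$, all of whose moments are bounded by such constants. For $s\in(0,1)$, $W^{s,2}(\bR)$ is the space of $f\in L^2(\bR)$ with $\iint|f(y)-f(y')|^2|y-y'|^{-1-2s}\dd y\dd y'<\infty$. For $s>\frac12$ we take continuous representatives.

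\section{Solution concepts for SVEs}\label{sol}

\begin{assum}\label{aK}
The kernel $K$ is completely monotone, and $K(t)\asymp t^{\alpha-1}$ on $(0,1]$ for some $\alpha\in(\frac12,1]$. We put $H:=\alpha-\frac12$.
\end{assum}

This covers the fractional kernel, the Gamma kernel $e^{-\beta t}t^{\alpha-1}/\Gamma(\alpha)$, and finite sums of decaying exponentials with positive weights ($\alpha=1$). Complete monotonicity gives $|K^{(j+1)}(t)|\le2|K^{(j)}(t/2)|/t$, and hence
\begin{equation}\label{Kder}
|K^{(j)}(t)|\le Ct^{\alpha-1-j},\qquad j=0,1,2,\quad 0<t\le 2T+2.
\end{equation}

\begin{assum}\label{aC}
The drift $b$ is bounded and measurable. The coefficient $\sigma$ is bounded, satisfies $\inf\sigma>0$, and is H\"older continuous of some order $\gamma_0\in(0,1]$. The forcing term $x$ is a square-integrable Borel function on $[0,T]$.
\end{assum}

\begin{defi}
A \emph{weak solution} of \eqref{SVE} consists of a filtered probability space, a Brownian motion $W$ for that filtration, and an adapted process $X$ such that $X-x$ is continuous and \eqref{SVE} holds a.s.\ for each $t$. It is a \emph{strong solution} if $X$ is adapted to the augmented filtration of $W$. \emph{Pathwise uniqueness} holds if two solutions on the same filtered space with the same $W$ coincide a.s. The equation is \emph{strongly well-posed} if a strong solution exists and pathwise uniqueness holds.
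\end{defi}

By \eqref{Kder} and the Burkholder--Davis--Gundy (BDG) inequality, every solution satisfies
\begin{equation}\label{mom}
\|(X_t-x(t))-(X_{t'}-x(t'))\|_q\le C_q|t-t'|^H\qquad\text{for all }q\ge2.
\end{equation}
We use three known facts.
\begin{itemize}
\item[(F1)] Under Assumptions \ref{aK} and \ref{aC} a weak solution exists. For $b=0$ this follows from \cite[Theorem 1.2]{ACLP21}, continuity being a consequence of \eqref{mom}. Girsanov's theorem then adds the drift.
\item[(F2)] Weak existence and pathwise uniqueness imply that every solution is strong and that the law of $(X,W)$ is unique \cite{YW71,Ku14}.
\item[(F3)] If $\tilde K$ is completely monotone with $0<\tilde K(0+)<\infty$, there is a locally integrable, completely monotone $L$ with $\tilde K/\tilde K(0+)+L*\tilde K=1$ \cite[Theorem 5.5.4]{GLS90}.
\end{itemize}

\section{Main results}\label{main}

\begin{theo}\label{thmA}
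Let Assumptions \ref{aK} and \ref{aC} hold. Suppose that either
\begin{itemize}
\item[(i)] $\sigma$ is the sum of a bounded Lipschitz function and a function in $W^{s,2}(\bR)$, for some $s\in(1-H,1)$; or
\item[(ii)] $\sigma$ is $\gamma$-H\"older continuous with $\alpha\gamma>\frac12$.
\end{itemize}
Then \eqref{SVE} is strongly well-posed.
\end{theo}

Case (i) is the main assertion. Case (ii) comes out of the same proof. For bounded coefficients in dimension one, it shows that the weak solutions found in \cite{Ha23} for the fractional kernel are strong, and that the drift need not be continuous.

\begin{theo}\label{thmB}
Let Assumption \ref{aK} hold with $\alpha<1$, and let $0<\gamma<1-\alpha$. Let $\sigma=\sigma_\gamma$ be given by \eqref{cusp}, let $b$ be bounded and measurable, and let $x$ be Lipschitz. Then, for every $T>0$, the SVE \eqref{SVE} has a weak solution but no strong solution, and pathwise uniqueness fails.
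\end{theo}

\begin{cor}\label{corC}
Let Assumption \ref{aK} hold, let $b$ be bounded and measurable, and let $x$ be Lipschitz. Consider coefficients $\sigma$ as in Assumption \ref{aC}.
\begin{itemize}
\item[(a)] The equation is strongly well-posed for every $\sigma$ with distributional derivative in $L^p(\bR)$ if $1/\alpha<p\le2$. This is false if $1\le p<1/\alpha$.
\item[(b)] For $\sigma=\sigma_\gamma$ the equation is strongly well-posed if $\alpha+\gamma>1$, and has no strong solution if $\alpha+\gamma<1$.
\item[(c)] If $H<\frac12$, then Theorem \ref{thmA}(i) is false for every $s\in(0,1-H)$.
\end{itemize}
\end{cor}

\begin{proof}
Let $\sigma'\in L^p$ with $1<p\le2$. A mollification of $\sigma$ is bounded and Lipschitz. The remainder lies in $W^{1,p}(\bR)$, hence in $W^{s,2}(\bR)$ for all $s<\frac32-\frac1p$. Moreover $\frac32-\frac1p>1-H$ if and only if $\alpha p>1$, and $\sigma_\gamma'\in L^p$ if and only if $(1-\gamma)p<1$. The positive assertions now follow from Theorem \ref{thmA}. For the negative ones, apply Theorem \ref{thmB}, taking $\gamma$ close to $1-\alpha$ in (a) and (c).
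\end{proof}

\begin{exam}
Since $1-\alpha<\frac12$, Corollary \ref{corC}(a) applies to $\sigma(y)=\ep+\sqrt{y^+\wedge R}$ for all $\ep,R>0$ and all $H\in(0,\frac12]$. The square-root singularity destroys pathwise uniqueness in the rough Heston model \cite{Ne26,Hu26a}, but it is harmless when $\sigma$ is bounded away from zero.
\end{exam}

\section{Proof of the main theorems}\label{proof}

Assumptions \ref{aK} and \ref{aC} are in force throughout. Section \ref{pre} contains estimates for one solution, and Section \ref{key} an estimate for the difference of two. Both theorems rely on them.

\subsection{Preliminaries}\label{pre}

Let $X$ be a solution. For $u\le t$ put
\[
\Theta_u(t):=x(t)+\int_0^uK(t-r)\{b(X_r)\dd r+\sigma(X_r)\dd W_r\},\quad
\hat X_{u,t}:=\Theta_u(t)+\int_u^tK(t-r)\sigma(\Theta_u(r))\dd W_r.
\]
Given $\cF_u$, the variable $\hat X_{u,t}$ is Gaussian with mean $\Theta_u(t)$ and variance $\asymp(t-u)^{2H}$. The conditional BDG inequality gives first the left and then the right bound in
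\begin{equation}\label{euler}
\bE_u|X_t-\Theta_u(t)|^q\le C_q(t-u)^{Hq},\qquad
\bE_u|X_t-\hat X_{u,t}|^q\le C_q(t-u)^{H(1+\gamma_0)q}.
\end{equation}
The next lemma is proved in the Appendix.

\begin{lemm}\label{dens}
Let $\ep_0=\gamma_0/8$ and $0\le u<t\le T$. Almost surely, the conditional law of $X_t$ given $\cF_u$ has a density $p$ with
\[
p(y)\le C(t-u)^{-H},\qquad|p(y)-p(y')|\le C(t-u)^{-H(1+\ep_0)}|y-y'|^{\ep_0}.
\]
\end{lemm}

\begin{lemm}\label{occ}
Let $q\ge2$ and $J\subset[0,T]$.
\begin{itemize}
\item[(i)] For Borel $g\ge0$ we have $\|\int_Jg(X_r)\dd r\|_q\le C_q\|g\|_{L^1}|J|^{1-H}$.
\item[(ii)] Suppose that $H<\frac12$ and that $x$ is continuous. There are $\ep_1\in(0,1)$ and an atomless random measure $\lambda$ on $[0,T]$, carried by $\{X=0\}$, such that
\begin{equation}\label{lt}
\|\lambda(J)\|_q\le C_q|J|^{1-H},\qquad
\Big\|\int_J\chi(X_r)\dd r-\lambda(J)\Big\|_q\le C_q\ell^{\ep_1}|J|^{1-H-H\ep_1}
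\end{equation}
for every probability density $\chi$ supported in $[-\ell,\ell]$. Moreover $\bE\lambda([0,T])>0$.
\end{itemize}
\end{lemm}

\begin{proof}
(i) Lemma \ref{dens} gives $\bE_u\int_u^vg(X_r)\dd r\le C\|g\|_{L^1}(v-u)^{1-H}$. For integer $q$, write the $q$-th power as $q!$ times an integral over ordered times and condition successively.

(ii) Let $\phi$ be the difference of two probability densities supported in $[-\ell,\ell]$, and put $\varrho=\ell|J|^{-H}$. By Lemma \ref{dens}, $|\bE_u\phi(X_r)|\le C\ell^{\ep_0}(r-u)^{-H(1+\ep_0)}$. Cut $J$ into $n$ equal parts. From the integral of $\phi(X)$ over each part, subtract its conditional expectation at the left endpoint. The discrete BDG inequality and (i) give
\[
\Big\|\int_J\phi(X_r)\dd r\Big\|_q\le C_q|J|^{1-H}\big(n^{H-1/2}+\varrho^{\ep_0}n^{H(1+\ep_0)}\big).
\]
If $\varrho\le1$, take $n=\lceil\varrho^{-\ep_0/2}\rceil$. The right side is then at most $C_q|J|^{1-H}\varrho^{\ep_1}$ with $\ep_1=\frac{\ep_0}2(\frac12-H)$. If $\varrho>1$, the same bound follows from (i). Hence $\int_J\chi(X_r)\dd r$ converges as $\ell\to0$, in $L^q$, and a.s.\ along a fixed dyadic family of mollifiers. The limit $\lambda(J)$ satisfies \eqref{lt}. Kolmogorov's criterion gives a continuous non-decreasing version of $t\mapsto\lambda([0,t])$. It is constant on intervals where $X$ does not vanish.

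Finally, $\bE\lambda([0,T])=\int_0^Tp_t(0)\dd t$, where $p_t$ is the continuous density of $X_t$. Fix $t>0$, $h\in(0,t)$ and $\varrho\in(0,1)$. On the event $\{|\Theta_{t-h}(t)|\le h^H\}$, \eqref{euler} gives
\[
\bP\big(|X_t|\le2\varrho h^H\,\big|\,\cF_{t-h}\big)\ge c\varrho-C\varrho^{-1}h^{H\gamma_0}.
\]
By Lemma \ref{dens}, the conditional density then satisfies $h^Hp(0)\ge c-C\varrho^{-2}h^{H\gamma_0}-C\varrho^{\ep_0}$. This is positive if first $\varrho$ and then $h$ are chosen small. The event has positive probability. Indeed, on $[0,t-h]$ the process $u\mapsto\Theta_u(t)$ has bounded drift, and its diffusion coefficient is bounded above and below. Subtract the linear function joining $x(t)$ to $0$, and remove the drift by Girsanov's theorem. What remains is a Brownian motion run with a bounded clock, which stays in $[-h^H,h^H]$ with positive probability. Thus $p_t(0)>0$ for all $t>0$.
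\end{proof}

\subsection{Key estimate for the difference of two solutions}\label{key}

Let $(W,\bar W)$ be a two-dimensional Brownian motion on a filtered space. For $\eta\in[0,1]$ put $\rho=1-\eta^2$ and $W'=\rho W+\sqrt{1-\rho^2}\,\bar W$. Let $X$ solve \eqref{SVE} with drift $b$ and noise $W$. Let $X'$ solve it with a bounded drift $b'$ and noise $W'$, and the same $K,\sigma,x$. Define
\begin{gather*}
Z:=X-X',\qquad\Delta:=\sigma(X)-\sigma(X'),\\
M_t:=\int_0^t\sigma(X_r)\dd W_r-\int_0^t\sigma(X'_r)\dd W'_r,\qquad
S_t:=M_t+\int_0^t\{b(X_r)-b'(X'_r)\}\dd r.
\end{gather*}
Then $Z_t=\int_0^tK(t-r)\dd S_r$. The increment of $\langle M\rangle$ over $J$ is
\begin{equation}\label{A}
A(J):=\int_J\{\Delta_r^2+2\eta^2\sigma(X_r)\sigma(X'_r)\}\dd r.
\end{equation}
We also put $Z^h_t:=\int_0^tK(t+h-r)\dd S_r$. No constant below depends on $\eta$.

\begin{prop}\label{reg}
Let $s\in(0,1)$ and $\beta\in(0,1]$. Suppose that
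\begin{equation}\label{Hs}
|\Delta_r|\le|Z_r|^sG_r,\qquad\text{where }\Big\|\int_JG_r^2\dd r\Big\|_q\le C_q|J|^\beta\ \text{ for all $q$ and $J$}.
\end{equation}
Let $0<\xi<\alpha$ with $\xi(1-s)<\alpha-1+\beta/2$, and let $0<H'<H$. Then a.s., for all $h\in(0,1]$ and $t,t'\in[0,T]$ with $|t-t'|\le h$,
\begin{equation}\label{regZ}
|Z_{t'}-Z_t|+|Z^h_t-Z_t|\le\Xi\big(h^{\xi(1-s)}|Z_t|^s+h^\xi+\eta h^{H'}\big).
\end{equation}
\end{prop}

\begin{proof}
The martingale $M$ is a Brownian motion run with a bounded clock, so $\osc_JM\le\Xi A(J)^{1/2-\ep}$ for each small $\ep>0$. Distinguishing whether $A(J)\ge|J|^4$, we get $\osc_JM\le\Xi(|J|^{-4\ep}A(J)^{1/2}+|J|)$. By Kolmogorov's criterion, $\int_JG_r^2\dd r\le\Xi|J|^{\beta-\ep}$ for all $J$. Taking $\ep$ small, we obtain a random constant $\Xi_0$ such that
\begin{equation}\label{oscS}
\osc_JS\le\Xi_0|J|^{1-\alpha}\Big(|J|^{\xi(1-s)}\sup_J|Z|^s+|J|^\xi+\eta|J|^{H'}\Big)\qquad\text{for all }J.
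\end{equation}
The rest of the proof is deterministic. Since $S$ is H\"older of order greater than $1-\alpha$, we may integrate by parts. For $t_1<t_2=t_1+h$ and $k_h:=K(\cdot+h)-K$,
\begin{align*}
Z_{t_2}-Z_{t_1}&=K(h)(S_{t_2}-S_{t_1})+\int_0^hK'(v)(S_{t_2-v}-S_{t_2})\dd v\\
&\quad+k_h(t_1)S_{t_1}+\int_0^{t_1}k_h'(v)(S_{t_1-v}-S_{t_1})\dd v,
\end{align*}
the second line being absent if $t_1=0$. By \eqref{Kder}, $|k_h(v)|+v|k_h'(v)|\le Cv^{\alpha-1}\min\{1,h/v\}$. Let $\omega(v)$ be $v^{\alpha-1}$ times the largest oscillation of $S$ on an interval of length at most $v$ ending at $t_1$ or $t_2$. Then
\begin{equation}\label{ibp}
|Z_{t_2}-Z_{t_1}|\le C\omega(h)+C\min\{1,h/t_1\}\,\omega(t_1)+C\int_0^{T+1}\min\{1,h/v\}\,\omega(v)\frac{\dd v}v.
\end{equation}
Fix $t$ and a number $z>|Z_t|$. Put
\[
\varphi(v):=z+v^\xi+\eta v^{H'},\quad
\Omega(v):=v^{\xi(1-s)}\varphi(v)^s+\eta v^{H'},\quad
D:=1\vee\sup_u\frac{|Z_u|}{\varphi(|u-t|)}<\infty.
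\]
Note that $v^\xi\le\Omega(v)\le2\varphi(v)$. Take $\{t_1,t_2\}=\{t,t'\}$ and $h=|t-t'|$. The intervals defining $\omega(v)$ lie within distance $v+h$ of $t$. So \eqref{oscS} gives
\[
\omega(v)\le C\,\Xi_0D^s\,\Omega(h)\times
\begin{cases}(v/h)^{\min\{\xi(1-s),H'\}},&v\le h,\\(v/h)^{\max\{\xi,H'\}},&v\ge h.\end{cases}
\]
Both exponents lie in $(0,1)$, so \eqref{ibp} yields $|Z_{t'}-Z_t|\le C\,\Xi_0D^s\Omega(h)$. As $t'$ is arbitrary, $D\le1+C\,\Xi_0D^s$, and therefore $D\le(C\,\Xi_0)^{1/(1-s)}$. Let $z\downarrow|Z_t|$. By Young's inequality, $\Omega(h)$ is at most a constant times the bracket in \eqref{regZ}. This bounds $|Z_{t'}-Z_t|$.

For the second term, apply the same argument on $[0,T+1]$ to the stopped path $S_{\cdot\wedge t}$. Its convolution with $K$ equals $Z$ on $[0,t]$ and equals $Z^h_t$ at time $t+h$. It satisfies \eqref{oscS}, because the right side of \eqref{oscS} increases with $J$.
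\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

We first prove a comparison principle. It uses a convexity inequality that is standard for deterministic equations with memory; see for example \cite{Za08}.

\begin{prop}\label{comp}
Assume (i) or (ii) of Theorem \ref{thmA}. Let $\eta=0$, let $b\le b'$, and let $b$ be Lipschitz. Then $X\le X'$ a.s.
\end{prop}

\begin{proof}
\emph{Step 1: choice of exponents.} In case (i), let $f$ be the $W^{s,2}$ part of $\sigma$, and put $g(y)^2=\int|f(y)-f(v)|^2|y-v|^{-1-2s}\dd v$. Then $g\in L^2$. Averaging $|f(y)-f(v)|+|f(v)-f(y')|$ over $v$ between $y$ and $y'$ gives
\[
|f(y)-f(y')|\le|y-y'|^s(g(y)+g(y')).
\]
By Lemma \ref{occ}(i), \eqref{Hs} holds with $G=C+g(X)+g(X')$ and $\beta=1-H$. Here $\alpha-1+\beta/2=H/2$, so $\xi=\frac12$ is allowed in Proposition \ref{reg}.

In case (ii) we may assume $\gamma<1$. Then \eqref{Hs} holds with $s=\gamma$, constant $G$ and $\beta=1$. Since $\alpha(1-\gamma)<H$, every $\xi<\alpha$ is allowed. In both cases we can fix an allowed $\xi$ with
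\begin{equation}\label{xi}
\xi(2s-1)>1-\alpha.
\end{equation}

\emph{Step 2: an It\^o inequality.} For $h\in(0,1]$ put $P=Z^h$, $k=K(h)$ and $\tilde K=K(\cdot+h)$, and take $L$ from (F3). Differentiating the identity in (F3) gives a Volterra equation of the second kind for $L$ with smooth data. So $L$ is smooth on $[0,\infty)$. The identity also gives $P/k+L*P=S$.

Put $z=h^\xi$. Choose a convex $C^2$ function $\phi$ that vanishes on $(-\infty,0]$ and satisfies $0\le\phi'\le1$, $\phi''\le2z^{-1}\1_{[0,z]}$ and $y^+-z\le\phi(y)\le y^+$. We have
\[
(L*P)'(t)=L(t)P_t+\int_0^t(-L'(v))(P_t-P_{t-v})\dd v,\qquad L\ge0,\quad-L'\ge0.
\]
Convexity therefore gives $\phi'(P)\,(L*P)'\ge(L*\phi(P))'$. By It\^o's formula,
\begin{equation}\label{ito}
\frac{\phi(P_t)}k+(L*\phi(P))(t)\le\int_0^t\phi'(P_r)\dd S_r+\frac k2\int_0^t\phi''(P_r)\Delta_r^2\dd r.
\end{equation}

\emph{Step 3: the limit $h\to0$.} By \eqref{regZ} and Young's inequality, $|Z_r-P_r|\le\frac12|Z_r|+\Xi z$. So $|P_r|\le z$ implies $|Z_r|\le\Xi z$. The expectation of the last term in \eqref{ito} is thus at most
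\[
kz^{2s-1}\,\bE\Big[\Xi\int_0^TG_r^2\dd r\Big]\le Ch^{\alpha-1+\xi(2s-1)},
\]
which tends to zero by \eqref{xi}. Next, $b(X)-b'(X')\le C|Z|$, and $|Z|\le Z^++|Z-P|$ where $P>0$. By \eqref{regZ}, $\bE\int_0^T|Z_r-P_r|\dd r\to0$. Put $U(t)=\bE\int_0^tZ_r^+\dd r$. The expectation of the right side of \eqref{ito} is then at most $CU(t)+o(1)$, uniformly in $t$. Convolving with $\tilde K\le K$ and using (F3), we get
\[
\int_0^t\bE\phi(P_r)\dd r\le C(K*U)(t)+o(1).
\]
Letting $h\to0$ gives $U\le C\,K*U$. Since $U$ is bounded, iteration gives $U=0$.
\end{proof}

By Proposition \ref{comp}, (F1) and (F2), the equation is strongly well-posed for bounded Lipschitz drifts. Fix a Brownian motion $W$. For such a drift $f$, let $X^f$ be the solution driven by $W$. For any bounded measurable $f$, put
\[
\vartheta^f:=\frac{f(X^0)}{\sigma(X^0)},\qquad
\mathcal D^f:=\exp\Big(\int_0^T\vartheta^f_r\dd W_r-\frac12\int_0^T(\vartheta^f_r)^2\dd r\Big).
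\]
The driftless equation has a unique joint law. By Girsanov's theorem, every weak solution $(Y,B)$ with drift $f$ therefore satisfies
\begin{equation}\label{gir}
\bE F(Y_t,B)=\bE\Big[F\Big(X^0_t,\,W-\int_0^\cdot\vartheta^f_r\dd r\Big)\mathcal D^f\Big]
\end{equation}
for bounded measurable $F$. By Lemma \ref{occ}(i), $X^0$ spends no time in a given null set. Hence, if $f_n\to b$ boundedly and a.e., then $\vartheta^{f_n}\to\vartheta^b$ in $L^2([0,T]\times\Omega)$ and $\mathcal D^{f_n}\to\mathcal D^b$ in $L^2(\Omega)$.

Choose Lipschitz functions $b_n\to b$ boundedly and a.e. By Proposition \ref{comp}, both $X^{b_n}$ and $X^{b_m}$ lie between $X^{b_n\wedge b_m}$ and $X^{b_n\vee b_m}$. So \eqref{gir} gives
\[
\bE|X^{b_n}_t-X^{b_m}_t|\le\bE\big[(X^0_t-x(t))(\mathcal D^{b_n\vee b_m}-\mathcal D^{b_n\wedge b_m})\big]\to0\qquad(n,m\to\infty).
\]
Thus $X^{b_n}_t\to\Phi_t(W)$ in $L^1$, where $\Phi_t$ is a Borel function of the path up to time $t$. Let $(Y,B)$ be any weak solution with drift $b$. By \eqref{gir}, $(X^{b_n}_t,W)$ converges in law to $(Y_t,B)$. So $(Y_t,B)$ has the law of $(\Phi_t(W),W)$, and $Y_t=\Phi_t(B)$ a.s. Every weak solution is therefore the same adapted function of its noise. Together with (F1), this proves Theorem \ref{thmA}.\qed

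\subsection{Proof of Theorem \ref{thmB}}

Assume the hypotheses of the theorem. Decreasing $T$, we may suppose that it is a negative power of $2$. We work with a pair as in Section \ref{key}, with $b'=b$ and $\eta\in(0,1]$. Let $\lambda$ be the measure of Lemma \ref{occ}(ii) for $X$.

\subsubsection{Exponents and quiet intervals}

Put
\[
s:=\gamma+\frac12,\qquad\xi_*:=\frac H{1-2\gamma},\qquad\theta_*:=\xi_*+\frac12-H.
\]
Then $\xi_*>H+2H\gamma$. The hypothesis $\gamma<\frac12-H$ says that $\xi_*<\frac12$, that is, $\theta_*<1-H$. For a time scale $\tau$, the natural sizes of $Z$, of the increments of $M$, and of $\lambda$ are $z_*=\tau^{\xi_*}$, $m_*=\tau^{\theta_*}$ and $\lambda_*=\tau^{1-H}$. They satisfy
\[
z_*^{1-s}=\tau^{H/2},\qquad z_*^{2s}\lambda_*=m_*^2,\qquad\tau^{-1/2}z_*\lambda_*=m_*.
\]
With $\ep_1$ from Lemma \ref{occ}, fix the small numbers
\begin{gather*}
\kappa_1:=\frac{H\gamma}2,\qquad\kappa:=\frac{\ep_1\kappa_1H}6,\qquad
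\mu:=\min\Big\{\frac{\kappa H}4,\frac{1-H-\theta_*}2\Big\},\qquad\theta:=\theta_*+\mu,\\
\nu:=\frac\mu4\Big(\frac1s-1\Big),\qquad\delta:=\frac{\nu(1-H-\theta)}6.
\end{gather*}
Thus $0<6\delta<\nu<\mu/4$, $\ 8\mu<\kappa<\kappa_1$, and $\mu/s=\mu+4\nu$.

From now on $\tau$ is a negative power of $2$. An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $j$, it fails with probability at most $C_j\tau^j$. Here $C_j$ must not depend on $\tau$, $\eta$ or the position of the interval considered. We write $U\prec V$ if, for every $\ep>0$, $U\le\tau^{-\ep}V$ w.o.p. A statement holds ``on $E$'' if only its failures inside the event $E$ are counted. Bounds $\|U\|_q\le C_qV$ for all $q$ imply $U\prec V$. Polynomially many such statements can be imposed at once.

\begin{defi}
For a dyadic interval $I=[t,t+\tau]$, let
\[
I^\circ:=\{r\in I:\lambda([r,t+\tau])\ge\tau^{1-H+\delta}\}.
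\]
We call $I$ \emph{quiet} if $A(I^\circ)\le\tau^{2\theta}$. The \emph{blocks} of $I$ are its dyadic subintervals of length $\tau'$, the largest power of $2$ not exceeding $\tau^{1+\nu}$.
\end{defi}

The set $I^\circ$ is an initial segment of $I$, possibly empty, and $\lambda(I\setminus I^\circ)\le\lambda_*\tau^\delta$. We will show that a quiet interval consists almost entirely, in the sense of $\lambda$, of quiet blocks. The counting is done by the next lemma.

\begin{lemm}\label{trap}
Let $0<2m<\bar m$. Let $N^1,N^2,\dots$ be continuous local martingales in one filtration, defined on consecutive time intervals, with arbitrary adapted initial values. Call $i$ \emph{active} if $\sup|N^i|\ge m$. Call $i$ \emph{returning} if $\sup|N^i|<\bar m$ and the terminal value of $|N^i|$ is at most $m/2$. The probability that there are at least $n$ active indices, the first $n$ of which are all returning, is at most $(1-m/(2\bar m))^n$.
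\end{lemm}

\begin{proof}
Condition on the past at the first time when $|N^i|\ge m$. By optional stopping, the probability that $|N^i|$ then reaches $m/2$ before $\bar m$ is at most $(\bar m-m)/(\bar m-m/2)\le1-m/(2\bar m)$. Apply this at the successive activation times.
\end{proof}

\subsubsection{Passing from one scale to the next}

\begin{prop}\label{desc}
Let $I\subset[0,T]$ be a dyadic interval of length $\tau$. W.o.p., if $I$ is quiet, then its non-quiet blocks have total $\lambda$-measure at most $3\lambda_*\tau^\delta$.
\end{prop}

\begin{proof}
Write $I=[t,t+\tau]$. If $\lambda(I^\circ)\le\lambda_*\tau^\delta$, there is nothing to prove. So we work on
\[
E:=\{I\text{ is quiet},\ \lambda(I^\circ)>\lambda_*\tau^\delta\}.
\]
Partition $I$ into equal dyadic \emph{cells} of length $\asymp\tau^{1+\kappa}$. For small $\tau$, each block is a union of cells. Let $\cJ$ be the set of cells contained in $I^\circ$. Put $\ell=\tau^{H+\kappa_1H/3}$. By \eqref{lt},
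\begin{equation}\label{lt2}
\Big\|\int_J\chi(X_r)\dd r-\lambda(J)\Big\|_q\le C_q\lambda_*\tau^{2\kappa}
\end{equation}
for every $J\subset I$ and every probability density $\chi$ supported in $[-\ell,\ell]$. Also, by Kolmogorov's criterion, $\lambda(J)\le\Xi|J|^{1-H-\ep}$ for all $J$ at once, for each $\ep>0$.

\medskip\noindent\emph{Step 1: $Z$ is small on the zero set of $X$.} We show that on $E$,
\begin{equation}\label{step1}
\eta\prec\tau^{\xi_*-H},\qquad\sup_I|Z|\prec z_*,\qquad
\sum_{J\in\cJ}\lambda(J)\sup_J|Z|\prec z_*\lambda_*\tau^{\mu+4\nu}.
\end{equation}
The uniform bound on $\lambda$ and $H<\frac12$ give $\tau^{1+2\delta}\prec|I^\circ|$ on $E$. By \eqref{A}, $A(I^\circ)\ge2\eta^2|I^\circ|$. Hence $\eta\prec\tau^{\theta-1/2-\delta}\le\tau^{\xi_*-H}$, which is the first bound.

For the coefficient \eqref{cusp} we have
\begin{equation}\label{Dbound}
|\Delta|\le C\min\{|Z|^\gamma,\ |Z||X|^{\gamma-1}\}.
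\end{equation}
So $|\Delta|\le C|Z|^{s'}|X|^{\gamma-s'}$ for $s'\in[\gamma,s)$. By Lemma \ref{occ}(i), \eqref{Hs} holds with exponent $s'$ and $\beta=1-H$. Apply Proposition \ref{reg} with $(s',\xi,H')$ close to $(s,\xi_*,H)$, and use the bound on $\eta$. For $a\in\{0,\kappa\}$ we get, on $E$,
\begin{equation}\label{mod}
|Z_{r'}-Z_r|\prec\tau^{aH/2}\,(|Z_r|\vee z_*)\quad\text{uniformly over $r,r'\in I$ with }|r-r'|\le C\tau^{1+a}.
\end{equation}

We also need a lower bound on $\Delta$. If $0<w\le1$, $X_r\in[w/4,w/2]$ and $|Z_r|\ge w$, then $X'_r\le0$ or $X'_r\ge w$. In either case $|\Delta_r|\ge cw^\gamma$. Put
\[
w_J:=\inf_J|Z|,\qquad\lambda_w(J):=\frac4w\int_J\1_{[w/4,w/2]}(X_r)\dd r.
\]
Then
\begin{equation}\label{coer}
A(J)\ge cw^{2s}\lambda_w(J)\qquad\text{whenever }w\le w_J\wedge1.
\end{equation}
By \eqref{lt2}, $|\lambda_w(J)-\lambda(J)|\prec\lambda_*\tau^{2\kappa}$ for all cells $J$ and all powers of two $w\in[\tau,\ell]$. There are at most $C\tau^{-\kappa}$ cells. Those in $\cJ$ cover $I^\circ$ except for part of one cell, which has $\lambda$-measure $\prec\lambda_*\tau^{\kappa/2}$. Therefore $\sum_{J\in\cJ}\lambda_w(J)\ge\frac12\lambda_*\tau^\delta$ w.o.p.\ on $E$.

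Take the power of two $w\in[z_*,2z_*)$. If $w_J\ge w$ for all $J\in\cJ$, then \eqref{coer} gives $A(I^\circ)\ge cm_*^2\tau^\delta$. For small $\tau$ this contradicts $A(I^\circ)\le m_*^2\tau^{2\mu}$. So $|Z|\le2z_*$ somewhere in $I$. Now \eqref{mod} gives the second bound in \eqref{step1}, and also $\osc_JZ\prec z_*\tau^{\kappa H/2}$ for every cell.

In particular $w_J\le\ell$ for all cells, w.o.p.\ on $E$. On each $J\in\cJ$ with $w_J\ge\tau$, apply \eqref{coer} with the largest power of two $w\le w_J$. This gives
\[
\sum_{J\in\cJ}w_J^{2s}\lambda(J)\prec A(I^\circ)+z_*^{2s}\lambda_*\tau^\kappa+\tau^{2s}\lambda_*\prec m_*^2\tau^{2\mu}.
\]
Since $2s>1$, H\"older's inequality yields $\sum_{J\in\cJ}w_J\lambda(J)\prec z_*\lambda_*\tau^{\mu/s}$. Adding the oscillations, and using $\kappa H/2\ge\mu/s=\mu+4\nu$, we obtain the third bound.

\medskip\noindent\emph{Step 2: a coarse observation of $W$ nearly determines $\lambda$.} Take a dyadic grid in $I$ of mesh $h\asymp\tau^{1+\kappa_1}$. Let $\cE$ be generated by $\cF_t$ and the values of $W$ at the grid points. By \eqref{mom}, for $r\in I$,
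\[
\Big\|X_r-\Theta_t(r)-\sigma(X_t)\int_t^rK(r-v)\dd W_v\Big\|_q\le C_q\tau^{H+H\gamma}.
\]
Replace the integrand $K(r-\cdot)\1_{[t,r)}$ by its averages over the grid intervals. By \eqref{Kder}, this changes it by at most $Ch^H$ in $L^2(I)$. We obtain an $\cE$-measurable process $\tilde X$ with $\|X_r-\tilde X_r\|_q\le C_q\tau^{H+\kappa_1H}$.

Take $\chi$ in \eqref{lt2} smooth, with $|\chi'|\le C\ell^{-2}$. Replacing $X$ by $\tilde X$ there costs at most $C_q\tau\ell^{-2}\tau^{H+\kappa_1H}\le C_q\lambda_*\tau^{2\kappa}$. So $\lambda(J)$ is within $C_q\lambda_*\tau^{2\kappa}$, in $L^q$, of an $\cE$-measurable variable. The same then holds for $\bE[\lambda(J)|\cE]$ in place of that variable.

Let $\Lambda$ be the measure on $I$ that is uniform on each cell $J$ and gives it mass $\bE[\lambda(J)|\cE]$. For unions $J$ of consecutive cells we have shown
\begin{equation}\label{Lam1}
|\Lambda(J)-\lambda(J)|\prec\lambda_*\tau^{2\kappa},
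\end{equation}
and Jensen's inequality gives $\Lambda(J)\prec|J|^{1-H}$. Allowing for partial cells, we get, for all intervals $J\subset I$ at once,
\begin{equation}\label{Lam2}
\Lambda(J)\prec|J|^{1-H},\qquad|\Lambda(J)-\lambda(J)|\prec\lambda_*\tau^{\kappa/2}.
\end{equation}

\medskip\noindent\emph{Step 3: the observation adds little drift to $M$.} Enlarge the filtration on $I$ by $\cE$. Let $v^+$ be the first grid point after $v$, and put $u_v=(W_{v^+}-W_v)/(v^+-v)$. By the Brownian bridge decomposition \cite[Chapter VI]{Pr05}, the pair $(W-\int_t^\cdot u_v\dd v,\bar W)$ is a Brownian motion on $I$ in the enlarged filtration. Stochastic integrals of continuous adapted processes are the same in both filtrations. Hence, on $I$,
\[
\dd S_v=\dd\tilde M_v+e_v\dd v,\qquad e_v:=(\Delta_v+\eta^2\sigma(X'_v))u_v+b(X_v)-b(X'_v),
\]
where $\tilde M$ is a local martingale in the enlarged filtration with the same quadratic variation as $M$. We claim that on $E$,
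\begin{equation}\label{drift}
\int_I|e_v|\dd v\prec m_*\tau^{\kappa_1}.
\end{equation}
Splitting at $|X|=|J|^H$ and using Lemma \ref{occ}(i), we get $\|\int_J|X_v|^{\gamma-1}\dd v\|_q\le C_q|J|^{1-H+H\gamma}$. On the part of a grid interval where $v^+-v\in[\varrho/2,\varrho]$, the supremum of $|u_v|$ has $L^q$ norm at most $C_q\varrho^{-1/2}$. Sum over dyadic $\varrho\le h$ and over the $\tau/h$ grid intervals. This gives
\[
\int_I|X_v|^{\gamma-1}|u_v|\dd v\prec\frac\tau h\,h^{1/2-H+H\gamma}\prec\tau^{1/2-H+\kappa_1},\qquad
\int_I|u_v|\dd v\prec\tau h^{-1/2}.
\]
By \eqref{Dbound} and \eqref{step1}, the term $\Delta u$ contributes $\prec z_*\tau^{1/2-H+\kappa_1}=m_*\tau^{\kappa_1}$. The term with $\eta^2$ contributes $\prec m_*\tau^{\xi_*-H-\kappa_1/2}$, and $\xi_*-H>4\kappa_1$. The terms with $b$ contribute at most $C\tau\le Cm_*\tau^H$. This proves \eqref{drift}.

\medskip\noindent\emph{Step 4: martingales that must return to zero.} Let $I_i=[t_i,t_{i+1}]$ be the blocks of $I$. For $r\in I_i$ define
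\begin{gather*}
\psi_i(r):=(\tau')^{-1/2}\int_r^{t_{i+1}}K(v-r)\,\Lambda(\mathrm dv),\\
N^i_r:=(\tau')^{-1/2}\int_{I_i}\Big(\int_0^{t_i}K(v-r')\dd S_{r'}\Big)\Lambda(\mathrm dv)+\int_{t_i}^r\psi_i(r')\dd\tilde M_{r'}.
\end{gather*}
Since $\Lambda$ is $\cE$-measurable, $N^i$ is a continuous local martingale in the enlarged filtration. Applying the stochastic Fubini theorem on each cell, we find
\begin{equation}\label{term}
N^i_{t_{i+1}}=(\tau')^{-1/2}\int_{I_i}Z_v\,\Lambda(\mathrm dv)-\int_{I_i}\psi_i(v)e_v\dd v.
\end{equation}
Because $(\alpha-1)+(1-H)=\frac12$, the first bound in \eqref{Lam2} and a dyadic decomposition give $\sup\psi_i\prec1$. For $r\in I_i^\circ$, the second bound gives $\Lambda([r,t_{i+1}])\ge\frac12(\tau')^{1-H+\delta}$ w.o.p. Hence $\psi_i\ge c(\tau')^\delta\ge\tau^{2\delta}$ on $I_i^\circ$.

Put $m=(\tau')^\theta\tau^{3\delta}$ and $\bar m=\tau^{\theta-\delta}$, so that $m\ge c\tau^{\theta+2\nu}$. Consider, on $E$, the blocks $I_i\subset I^\circ$. They form an initial sequence of blocks.

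\emph{Each of them is returning, w.o.p.} By \eqref{term}, \eqref{step1}, \eqref{Lam1} and \eqref{drift},
\[
|N^i_{t_{i+1}}|\prec m_*\tau^{-\nu/2}(\tau^{\mu+4\nu}+\tau^\kappa)+m_*\tau^{\kappa_1}\prec\tau^{\theta+3\nu}.
\]
So $|N^i_{t_{i+1}}|\le m/2$ w.o.p. The quadratic variation of $N^i$ is at most $A(I^\circ)\sup\psi_i^2\prec\tau^{2\theta}$. The exponential martingale inequality gives $\osc N^i\prec\tau^\theta$, so $\sup|N^i|<\bar m$ w.o.p.

\emph{Each non-quiet one is active, w.o.p.} In this case the quadratic variation of $N^i$ is at least $\tau^{4\delta}(\tau')^{2\theta}=m^2\tau^{-2\delta}$. A Brownian motion stays in an interval of length $2m$ for that long with probability at most $C\exp(-c\tau^{-2\delta})$.

By Lemma \ref{trap}, the number of non-quiet blocks inside $I^\circ$ is therefore $\prec\bar m/m\asymp\tau^{-\nu\theta-4\delta}$. Each block has $\lambda$-measure $\prec\lambda_*\tau^{\nu(1-H)}$. Their total measure is
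\[
\prec\lambda_*\tau^{\nu(1-H-\theta)-4\delta}=\lambda_*\tau^{2\delta},
\]
hence at most $\lambda_*\tau^\delta$ w.o.p. The blocks not contained in $I^\circ$ are covered by $I\setminus I^\circ$ and one block. They have measure at most $2\lambda_*\tau^\delta$ w.o.p. This completes the proof.
\end{proof}

\subsubsection{Non-existence of a strong solution}

Fix a small dyadic $\tau_0\le T$, and put $\tau_{k+1}=\tau_k'$. Let $Q_k$ be the total $\lambda$-measure of the quiet dyadic intervals of length $\tau_k$ in $[0,T]$.

An interval of length $\tau$ charged by $\lambda$ contains a zero of $X$. By \eqref{mom}, $|X|\prec\tau^H$ on all such intervals. By Lemma \ref{occ}(i), their number is $\prec\tau^{H-1}$. Proposition \ref{desc} therefore gives
\[
\bP\big(Q_k>Q_{k+1}+\tau_k^{\delta/2}\big)\le C\tau_k,
\]
with $C$ independent of $\eta$ and $k$.

Fix $\eta>0$. The first bound in \eqref{step1} shows that, with probability tending to one as $k\to\infty$, the event $E$ occurs for no interval of length $\tau_k$. Every quiet interval then has $\lambda$-measure at most $2\tau_k^{1-H+\delta}$. So $Q_k\to0$ in probability. Summing over $k$, and using $\tau_{k+1}\le\tau_k/2$, we obtain
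\begin{equation}\label{final}
\bP\big(Q_0>C\tau_0^{\delta/2}\big)\le C\tau_0\qquad\text{for all }\eta\in(0,1].
\end{equation}

Suppose that a strong solution $X=\Phi(W)$ exists. In the filtration of $(W,\bar W)$, the processes $X=\Phi(W)$ and $X'=\Phi(W')$ form a pair as above, for every $\eta$. For any square-integrable functional $F$, the Wiener chaos expansion shows that $F(W')\to F(W)$ in $L^2$ as $\eta\to0$. Hence $Z_t\to0$ in $L^2$ for each $t$, and $A([0,T])\to0$ in probability. With probability tending to one, all intervals of length $\tau_0$ are then quiet, so that $Q_0=\lambda([0,T])$. The law of $\lambda$ does not depend on $\eta$, so \eqref{final} gives
\[
\bP\big(\lambda([0,T])>C\tau_0^{\delta/2}\big)\le C\tau_0.
\]
Letting $\tau_0\to0$ yields $\lambda=0$ a.s., which contradicts Lemma \ref{occ}(ii). So there is no strong solution. By (F1) a weak solution exists, and by (F2) pathwise uniqueness fails.\qed

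\subsection{Some remarks on the proofs}

\subsubsection{Why the two thresholds agree}
The following count is heuristic and is not used above. The zero set of $X$ meets about $\tau^{-(1-H)}$ intervals of length $\tau$. In each of them the cusp can sustain a fluctuation of $M$ of size $\tau^{\theta_*}$. A martingale started at that size reaches size one with probability about $\tau^{\theta_*}$. The expected number of successes, $\tau^{\theta_*-(1-H)}$, diverges exactly when $\gamma<\frac12-H$. For $H=\frac12$ this range is empty, in agreement with Nakao's theorem.

\subsubsection{What remains open}
Both proofs need a positive power of the time scale to spare. They do not decide the endpoints $s=1-H$, $\alpha p=1$ and $\alpha+\gamma=1$. We have also restricted ourselves to bounded coefficients and to dimension one.

\appendix
\section{Appendix}

We prove Lemma \ref{dens}. Comparing with one Gaussian step is the method of Fournier and Printems \cite{FP10} and Debussche and Romito \cite{DR14}. We localize it in space to obtain a pointwise bound.

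\begin{proof}[Proof of Lemma \ref{dens}]
Let $\chi$ be a smooth probability density supported in $[-1,1]$, and write $\chi_\ell=\ell^{-1}\chi(\cdot/\ell)$. Put $R=(t-u)^H$ and $\ep=\gamma_0/4$. For $j\ge0$ let $p_j(y)=\bE_u\chi_{R2^{-j}}(X_t-y)$, computed with a regular conditional law. It suffices to prove the bounds below for rational $y$. We claim that
\begin{equation}\label{rec}
\|p_{j+1}-p_j\|_\infty\le C2^{-j\ep}\|p_j\|_\infty.
\end{equation}
Put $\varrho=2^{-j}$, $\ell=R\varrho$ and $\ell_1=R\varrho^{1-\ep}\in[\ell,R]$. Define $v\in[u,t)$ by $(t-v)^H=\ell_1$. Let
\[
\phi:=(\chi_{\ell/2}-\chi_\ell)(\cdot-y),\qquad w(z):=(1+|z-y|/\ell_1)^{-2},\qquad\Theta:=\Theta_v(t).
\]
The function $\phi$ has integral zero and is supported in $[y-\ell,y+\ell]$. Bounding the derivative of the Gaussian density of $\hat X_{v,t}$, we get
\[
|\bE_v\phi(\hat X_{v,t})|\le C\ell\,\ell_1^{-2}w(\Theta)=C\varrho^\ep\ell_1^{-1}w(\Theta).
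\]
By \eqref{euler} with $q=4$, each of $X_t$ and $\hat X_{v,t}$ lies in the support of $\phi$ with conditional probability at most $Cw(\Theta)^2$. Since $|\phi'|\le C\ell^{-2}$, the Cauchy--Schwarz inequality and \eqref{euler} give
\[
\bE_v|\phi(X_t)-\phi(\hat X_{v,t})|\le C\ell^{-2}\ell_1^{1+\gamma_0}w(\Theta)\le C\varrho^{(1-\ep)\gamma_0-2\ep}\ell_1^{-1}w(\Theta)\le C\varrho^\ep\ell_1^{-1}w(\Theta).
\]
Next, $w(X_t)\ge w(\Theta)(1+|X_t-\Theta|/\ell_1)^{-2}$. So Jensen's inequality and \eqref{euler} give $w(\Theta)\le C\,\bE_vw(X_t)$. A shift by at most $\ell$ changes $w$ by a bounded factor, and therefore
\[
\ell_1^{-1}\bE_uw(X_t)\le C\ell_1^{-1}\int w(z)p_j(z)\dd z\le C\|p_j\|_\infty.
\]
These bounds together prove \eqref{rec}.

Since $\|p_0\|_\infty\le C/R$ and $\prod_j(1+C2^{-j\ep})<\infty$, the functions $p_j$ are bounded by $C/R$. They converge uniformly to a density $p$ of the conditional law, with $\|p-p_j\|_\infty\le C2^{-j\ep}/R$. As $p_j$ is a mollification of $p$, we have $\|p_j'\|_\infty\le C2^j/R^2$. For $0<|y-y'|\le R$, choose $2^{-j}\asymp(|y-y'|/R)^{1/2}$. This gives
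\[
|p(y)-p(y')|\le CR^{-1}(|y-y'|/R)^{\ep/2}.
\]
For $|y-y'|>R$ the same inequality follows from $p\le C/R$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACLP21} E.~Abi Jaber, C.~Cuchiero, M.~Larsson, and S.~Pulido, A weak solution theory for stochastic Volterra equations of convolution type, {\it Ann.\ Appl.\ Probab.}, 31, 2924--2952, 2021.
\bibitem{Ba82} M.T.~Barlow, One dimensional stochastic differential equations with no strong solution, {\it J.\ London Math.\ Soc.}, 26, 335--347, 1982.
\bibitem{BMP10} K.~Burdzy, C.~Mueller, and E.~Perkins, Nonuniqueness for nonnegative solutions of parabolic stochastic partial differential equations, {\it Illinois J.\ Math.}, 54, 1481--1507, 2010.
\bibitem{CJ18} N.~Champagnat and P.-E.~Jabin, Strong solutions to stochastic differential equations with rough coefficients, {\it Ann.\ Probab.}, 46, 1498--1541, 2018.
\bibitem{DR14} A.~Debussche and M.~Romito, Existence of densities for the 3D Navier--Stokes equations driven by Gaussian noise, {\it Probab.\ Theory Related Fields}, 158, 575--596, 2014.
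\bibitem{FP10} N.~Fournier and J.~Printems, Absolute continuity for some one-dimensional processes, {\it Bernoulli}, 16, 343--360, 2010.
\bibitem{GLS90} G.~Gripenberg, S.O.~Londen, and O.~Staffans, {\it Volterra Integral and Functional Equations}, Cambridge University Press, 1990.
\bibitem{GP93} I.~Gy\"ongy and \'E.~Pardoux, On quasi-linear stochastic partial differential equations, {\it Probab.\ Theory Related Fields}, 94, 413--425, 1993.
\bibitem{Ha23} Y.~Hamaguchi, Weak well-posedness of stochastic Volterra equations with completely monotone kernels and non-degenerate noise, arXiv:2310.16030, 2023.
\bibitem{Han26} Y.~Han, Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full H\"older regime, arXiv:2611.07310, 2026.
\bibitem{Hu26a} F.~Huber, Pathwise non-uniqueness of the rough CIR and the rough Heston model, arXiv:2612.01310, 2026.
\bibitem{Hu26b} F.~Huber, When does pathwise uniqueness fail for stochastic Volterra equations? A kernel criterion and the Mytnik--Salisbury threshold, arXiv:2612.11270, 2026.
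\bibitem{Ku14} T.~Kurtz, Weak and strong solutions of general stochastic models, {\it Electron.\ Commun.\ Probab.}, 19(58), 1--16, 2014.
\bibitem{LG83} J.-F.~Le Gall, Applications du temps local aux \'equations diff\'erentielles stochastiques unidimensionnelles, in {\it S\'eminaire de Probabilit\'es XVII}, Lecture Notes in Math.\ 986, 15--31, Springer, 1983.
\bibitem{LXY26} P.-S.~Li, J.~Xiong, and X.~Yang, Pathwise uniqueness for the stochastic heat equation with a $3/4$-H\"older diffusion coefficient, arXiv:2611.26544, 2026.
\bibitem{MMP14} C.~Mueller, L.~Mytnik, and E.~Perkins, Nonuniqueness for a parabolic SPDE with $\frac34-\varepsilon$-H\"older diffusion coefficients, {\it Ann.\ Probab.}, 42, 2032--2112, 2014.
\bibitem{MP11} L.~Mytnik and E.~Perkins, Pathwise uniqueness for stochastic heat equations with H\"older continuous coefficients: the white noise case, {\it Probab.\ Theory Related Fields}, 149, 1--96, 2011.
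\bibitem{MS15} L.~Mytnik and T.S.~Salisbury, Uniqueness for Volterra-type stochastic integral equations, arXiv:1502.05513, 2015.
\bibitem{Na72} S.~Nakao, On the pathwise uniqueness of solutions of one-dimensional stochastic differential equations, {\it Osaka J.\ Math.}, 9, 513--518, 1972.
\bibitem{Ne26} E.~Neuman, Pathwise nonuniqueness in the rough Heston model, arXiv:2612.02277, 2026.
\bibitem{PS22} D.J.~Pr\"omel and D.~Scheffels, Pathwise uniqueness for singular stochastic Volterra equations with H\"older coefficients, arXiv:2212.08029, 2022.
\bibitem{Pr05} P.~Protter, {\it Stochastic Integration and Differential Equations}, 2nd edition, Springer, 2005.
\bibitem{Ts97} B.~Tsirelson, Triple points: from non-Brownian filtrations to harmonic measures, {\it Geom.\ Funct.\ Anal.}, 7, 1096--1142, 1997.
\bibitem{XZ26} J.~Xiong and J.~Zheng, Pathwise nonuniqueness for fractional Volterra equations in the subcritical regime, arXiv:2612.05782, 2026.
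\bibitem{YW71} T.~Yamada and S.~Watanabe, On the uniqueness of solutions of stochastic differential equations, {\it J.\ Math.\ Kyoto Univ.}, 11, 155--167, 1971.
\bibitem{Za08} R.~Zacher, Boundedness of weak solutions to evolutionary partial integro-differential equations with discontinuous coefficients, {\it J.\ Math.\ Anal.\ Appl.}, 348, 137--149, 2008.
\bibitem{Zv74} A.K.~Zvonkin, A transformation of the phase space of a diffusion process that removes the drift, {\it Math.\ USSR Sb.}, 22, 129--149, 1974.
\end{thebibliography}
\end{document}
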